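\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcounter{clm}
\newcommand{\claim}[2]{\par\medskip\refstepcounter{clm}\label{#1}%
\noindent(\theclm) \emph{#2}\par\medskip}
\newcommand{\bw}{\mathsf{bw}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{Topological Orderings with Low Bandwidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The {\em directed bandwidth} of a directed acyclic graph is the least $k$ for
which it has a topological ordering $f$ with $f(v)-f(u)\le k$ for every arc
$(u,v)$. It is \textsf{NP}-hard to compute on oriented trees [Garey et al., SIAM
Journal on Applied Mathematics, 1978]. Deciding whether it is at most $k$ is
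W[$t$]-hard for every $t$, already on oriented caterpillars [Bodlaender, WG 2021].

We prove that {\sc Directed Bandwidth} is FPT-approximable on all directed
acyclic graphs. In time $2^{2^{O(\sqrt k\log k)}}n^{O(1)}$ our algorithm either
determines that the directed bandwidth exceeds $k$, or finds a topological
ordering of bandwidth $2^{O(\sqrt k\log k)}$. With randomization, the same bound
is reached in polynomial time. The algorithm also accepts undirected edges, and
so it improves the doubly exponential bound of Chudnovsky, Lokshtanov and Nevo
for undirected {\sc Bandwidth}. We derive it from a more general theorem on
placing intervals with small overlap subject to difference constraints.
\end{abstract}

\section{Introduction}

A {\em mixed graph} is a graph in which some of the edges are oriented. The
oriented edges are called {\em arcs}. A {\em layout} of an $n$-vertex mixed graph
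$G$ is a bijection $f:V(G)\to\{1,\dots,n\}$ with $f(u)<f(v)$ for every arc
$(u,v)$. Its {\em bandwidth} is the largest value of $|f(u)-f(v)|$ on an edge
$uv$, oriented or not. We write $\bw(G)$ for the least bandwidth of a layout, and
set $\bw(G)=\infty$ if there is none. When no edge is oriented, computing
$\bw(G)$ is the {\sc Bandwidth} problem. When all edges are oriented, layouts are
topological orderings and the problem is {\sc Directed Bandwidth}.\footnote{It
should not be confused with {\sc Digraph Bandwidth}~\cite{JKLSS}, where arcs may
point backwards at no cost.}

{\sc Directed Bandwidth} was studied in 1978 by Garey, Graham, Johnson and
Knuth~\cite{GGJK}, and is problem GT41 of Garey and Johnson~\cite{GJ}. In terms
of matrices, it asks to permute a triangular matrix symmetrically into a narrow
band while keeping it triangular. In terms of scheduling, it asks to run unit
jobs on one machine so that each job follows each of its immediate predecessors
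within $k$ steps. See~\cite{BM} for its role in scheduling with precedence delays.

The problem is \textsf{NP}-complete even if the underlying graph is a
tree~\cite{GGJK}. With $k$ as the parameter, Bodlaender~\cite{Bod} showed that it
is W[$t$]-hard for every $t$ on oriented caterpillars, and Bodlaender and
Mallem~\cite{BM} showed that it is XNLP-complete. On the side of approximation, a
constant factor is known for dense instances~\cite{KWZ}. We are not aware of a
published algorithm with a non-trivial guarantee on all directed acyclic graphs.

More is known about undirected graphs. Here Saxe~\cite{Saxe} decides whether
$\bw(G)\le k$ in time $f(k)n^{k+1}$. The bandwidth can be approximated within a
factor polylogarithmic in $n$~\cite{Feige,DV}, but not within a constant unless
$\textsf{P}=\textsf{NP}$~\cite{DFU}. For guarantees independent of $n$, Dregi and
Lokshtanov~\cite{DL} find in polynomial time a layout of bandwidth $k^{O(k)}$ for
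any tree of bandwidth $k$. Recently Chudnovsky, Lokshtanov and Nevo~\cite{CLN}
settled the case of general undirected graphs, obtaining bandwidth
$(10^{85}k^{28})^{4^k}$ in time $2^{O(9^k)}n^{O(1)}$. The corresponding question
for topological orderings has remained open.

\smallskip\noindent
{\bf Problem 1.} {\em Are there computable functions $f$ and $g$, and an
algorithm running in time $f(k)n^{O(1)}$, which finds a layout of bandwidth at
most $g(k)$ for every directed acyclic graph $G$ with $\bw(G)\le k$?}
\smallskip

Two features of the undirected problem are lost in the presence of arcs. First,
an undirected layout can be folded to bring chosen vertices together, whereas
folding reverses arcs. Second, large undirected bandwidth is always witnessed by
a subtree~\cite{CLN}. Consider instead a directed path $v_1,\dots,v_n$ with the
additional arc $(v_1,v_n)$. Its only layout has bandwidth $n-1$, yet each of its
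proper subgraphs has bandwidth at most $2$. Indeed, without the arc
$(v_i,v_{i+1})$ we may use the order
$v_{i+1},\dots,v_{n-1},v_1,v_n,v_2,\dots,v_i$. Nevertheless, the answer to
Problem~1 is yes, and $g$ can be taken to be subexponential.

\begin{theorem}\label{thm:main}
Given a mixed graph $G$ and an integer $k\ge1$, one can in time
$2^{(k+1)^{O(\sqrt k)}}n^{O(1)}$ either determine that $\bw(G)>k$, or compute a
layout of $G$ of bandwidth less than $(k+1)^{2\sqrt{k+1}+2}$.
\end{theorem}

For undirected graphs this bound is asymptotically smaller than that
of~\cite{CLN}, and smaller than the bound of~\cite{DL} for trees. Unlike the
algorithm of~\cite{CLN}, ours does not output an obstruction when it rejects.
Randomization removes the dependence of the running time on $k$.

\begin{theorem}\label{thm:poly}
There is a randomized polynomial time algorithm that, given a mixed graph $G$
with $\bw(G)=k<\infty$, outputs a layout of $G$ which has bandwidth
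$(k+1)^{O(\sqrt k)}$ with probability at least $1/2$.
\end{theorem}

Our proof only uses that edges and arcs bound the differences between positions,
and we carry it out in that generality. An {\em interval network} consists of a
graph $G$, two real variables $\ell_v,r_v$ for each vertex $v$, and a set of
{\em constraints} $y-x\le a$. Here $a$ is an integer, and the variables $x,y$
belong to the same vertex or to adjacent vertices. We require that
$\ell_u-r_v\le0$ is a constraint whenever $u$ and $v$ are equal or adjacent. A
{\em solution} satisfies all the constraints. An {\em $\eps$-solution} satisfies
them with each $a$ replaced by $a+\eps|a|$. In both cases the intervals
$I_v=[\ell_v,r_v]$ are non-empty, and the intervals of adjacent vertices
intersect. The {\em load} is the largest number of these intervals that share a
point.

For example, $I_v$ may be the period during which the result of a job $v$ is kept
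for its successors. The constraints then express minimum and maximum delays, and
the load is the number of results stored at one time.

\begin{theorem}\label{thm:network}
Let $c\ge2$, $\Delta\ge1$, $W\ge1$ and $1/\eps\ge2$ be integers, and let
$N=c^{2\sqrt c+1}$. Suppose we are given these numbers and an interval network on
$n$ vertices, of maximum degree at most $\Delta$, with $|a|\le W$ in all
constraints. In time $(2/\eps)^{(\Delta N)^{O(1)}}(nW)^{O(1)}$ one can either
determine that the network has no integral solution of load at most $c$, or
compute an $\eps$-solution of load at most $N$.
\end{theorem}

\subsection{Proof Outline.}
A family of intervals has load at most $N$ exactly when it can be divided into
$N$ {\em tracks}, that is, sequences of disjoint intervals listed from left to
right. Once the tracks are known, what remains is a system of difference
constraints, which is easy to solve. We therefore search for the tracks, and
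compute positions only at the very end.

The search is a dynamic program over vertex sets. Suppose that few edges leave a
set $A$, and that the tracks enter $A$ only a few times. Then the constraints
inside $A$ affect the rest of the system only through shortest path distances
between a few variables. After rounding, these distances can be chosen in
$(\log n)^{f(c)}$ ways, which is affordable. So we need two things: a family
$\cF$ of vertex sets of size $f(c)n^{O(1)}$, and tracks that can be assembled in
few rounds from sets in $\cF$ which they enter rarely.

To define $\cF$ we compute an auxiliary ordering of the vertices, unrelated to
the unknown solution. Few edges leave any segment of this ordering. Conversely,
any set that few edges leave is a union of few segments. We put
$s=\lceil\sqrt c\,\rceil$ and divide the ordering into about $n^{1/s}$ cells,
then divide each cell in the same way, for $s$ levels. The family $\cF$ consists
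of the sets that can be cut out at $O(s)$ of the dividing points of one cell.
These points can be chosen in $(n^{1/s})^{O(s)}=n^{O(1)}$ ways.

Now fix a solution of load $c$. We group consecutive cells greedily, closing a
group as soon as its own load exceeds $c-s$ at some point, called its
{\em peak}. A group consists of one cell and a remainder of load at most $c-s$.
Both are simpler than the whole graph, and we obtain tracks for their components
by induction. Joining these multiplies the number of tracks by at most $c$. The
components have to be joined in the order in which they occur in the solution,
which the algorithm does not know. However, at most $s$ groups are present at any
peak, and so the union of the components that end before a peak lies in $\cF$.
Moreover, only few components end between two consecutive peaks. Each step of the
induction descends one level or lowers the load by $s$. Hence there are about
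$2\sqrt c$ steps, and $c^{O(\sqrt c)}$ tracks suffice.

\paragraph{Overview of the Paper.}
Section~\ref{sec:prelims} fixes notation and states the results that we quote.
Section~\ref{sec:order} constructs the auxiliary ordering.
Section~\ref{sec:tracks} shows that suitable tracks exist, and
Section~\ref{sec:dp} shows how to search for them. The three theorems are proved
in Section~\ref{sec:main}, and Section~\ref{sec:conclusion} lists some questions.

\section{Notation and Preliminary Results}\label{sec:prelims}
Graphs are finite and simple, logarithms are to base $2$, and
$[n]=\{1,\dots,n\}$. In a mixed graph, adjacency and degrees ignore the
orientations. We identify a connected component with its vertex set. An edge
{\em leaves} a vertex set $A$ if exactly one of its ends is in $A$. We write
$\delta(A)$ for the set of these edges, and $\partial A$ for the set of their
ends in $A$.

\paragraph{Orderings.}
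An {\em ordering} of a graph $G$ identifies $V(G)$ with $[n]$. Its {\em gaps} are
the numbers $0,\dots,n$, and an edge $uv$ {\em crosses} the gap $i$ if
$u\le i<v$. The {\em cutwidth} of the ordering is the largest number of edges
crossing one gap. A {\em segment} is a non-empty set $\{i+1,\dots,j\}$, and its
{\em end gaps} are $i$ and $j$. A {\em break} of a set $A$ is a pair $\{i,i+1\}$
of vertices exactly one of which is in $A$.

\begin{lemma}\label{lem:segment}
Let $X$ be a segment in an ordering of a connected graph $G$, of cutwidth at most
$w$, where $w\ge1$. Every edge that leaves a component of $G[X]$ crosses an end
gap of $X$, and $G[X]$ has at most $2w$ components.
\end{lemma}

\begin{proof}
An edge that leaves a component of $G[X]$ leaves $X$, and so crosses an end gap.
If $G[X]$ has several components, then each is left by an edge of $\delta(X)$.
These edges are distinct, and $|\delta(X)|\le2w$.
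\end{proof}

\begin{theorem}[\cite{GPRTW}]\label{thm:cutwidth}
Given a graph and an integer $b$, one can in time $2^{O(b^2\log b)}n^{O(1)}$ find
an ordering of cutwidth at most $b$, or determine that none exists.
\end{theorem}

The next result is needed only for Theorem~\ref{thm:poly}.

\begin{theorem}[\cite{Feige}]\label{thm:feige}
There is a randomized polynomial time algorithm that, given an undirected graph
$G$, outputs a layout which has bandwidth at most $\bw(G)\cdot(\log 2n)^{O(1)}$
with probability at least $3/4$.
\end{theorem}

\paragraph{Difference Constraints.}
We view a system of constraints as a weighted digraph on its variables, in which
$y-x\le a$ is an arc from $x$ to $y$ of weight $a$. For a walk $Q$ we write
$a(Q)$ for the sum of its weights, and $\|Q\|$ for the sum of their absolute
values. We put $a_\eta(Q)=a(Q)+\eta\|Q\|$. Walks without arcs are allowed.

\begin{lemma}[see~\cite{CLRS}]\label{lem:bf}
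A system of difference constraints has a solution if and only if it has no closed
walk of negative weight. In that case a solution can be found in polynomial time.
If there are $\nu$ variables and all weights are at least $-W$, where $W\ge0$,
the solution can be taken with values in $[-\nu W,0]$.
\end{lemma}

\section{Orderings with Few Breaks}\label{sec:order}
An ordering of small cutwidth may interleave two long paths that have little to
do with each other. Each path is then left by few edges but has many breaks. We
show that this can always be avoided.

The proof cuts the graph into a chain of simpler parts that are separated by
connected sets. This is a cutwidth version of the weak pre-layouts of Chudnovsky,
Lokshtanov and Nevo~\cite{CLN}. Related decompositions have been obtained from
Simon's factorization theorem~\cite{BP,BJMMP}.

\begin{lemma}\label{lem:order}
There is a polynomial time algorithm that, given a connected graph $G$ with an
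ordering of cutwidth at most $b$, outputs an ordering of cutwidth at most $2b^2$
in which every set $A\subseteq V(G)$ has at most $12b^2|\delta(A)|$ breaks.
\end{lemma}

\begin{proof}
We use induction on $b$. If $b=0$ then $G$ is a single vertex, so let $b\ge1$.
Call a connected vertex set $C$ {\em full} if some gap of the given ordering is
crossed by $b$ edges of $G[C]$. Then no other edge of $G$ crosses that gap.

Divide the given ordering into consecutive segments $V_1,\dots,V_p$ as follows.
Among the vertices not yet used, $V_i$ is the shortest initial segment that
contains a full set. If there is no such segment, $V_i$ consists of all remaining
vertices. Thus $V_i$ contains a full set for every $i<p$. Let $V_i'$ be $V_i$
without its last vertex. No component of $G[V_i']$ is full, so each inherits an
ordering of cutwidth at most $b-1$. By Lemma~\ref{lem:segment} there are at most
$2b$ such components.

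We reorder each of these components recursively. The new ordering lists
$V_1,\dots,V_p$ in turn. Within $V_i$ it lists the components of $G[V_i']$ one
after another, and then the last vertex of $V_i$. A segment contains a full set
exactly when one of its components is full, and there are at most $n$ recursive
calls in total. So the algorithm runs in polynomial time.

Consider a gap of the new ordering. Unless it lies between two vertices of some
$V_i'$, it separates the same sets as before, and at most $b$ edges cross it.
Suppose that it lies between two vertices of $V_i'$. The crossing edges with both
ends in $V_i'$ belong to one component, so there are at most $2(b-1)^2$ of them.
All other crossing edges also cross an end gap of $V_i'$. Hence the cutwidth is
at most $2(b-1)^2+2b\le2b^2$.

To count breaks, put $U_i=V_{i-1}\cup V_i\cup V_{i+1}\cup V_{i+2}$, where
$V_j=\emptyset$ for $j\notin[p]$.

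\claim{c:window}{Any two vertices $u,v\in V_i\cup V_{i+1}$ are joined by a walk
in $G[U_i]$.}

Take a walk from $u$ to $v$ with as few visits outside $U_i$ as possible. Suppose
that it visits a vertex $z\in V_j$ with $j<i-1$. The set $V_{i-1}$ contains a
full set $C$. In the given ordering, the corresponding gap has $z$ on its left
and $u,v$ on its right. Every edge crossing this gap lies in $G[C]$, so the walk
meets $C$ both before and after $z$. We can replace the portion in between by a
path in $G[C]$, a contradiction. If $j>i+2$, then $i+2<p$, and the same argument
applies to a full set in $V_{i+2}$. This proves~(\ref{c:window}).

Let $A\subseteq V(G)$. By induction, at most $12(b-1)^2|\delta(A)|$ breaks of $A$
lie inside the components that were ordered recursively. Call every other pair of
consecutive vertices a {\em joint}. At most $2b+1$ joints have their first vertex
in $V_i$. If one of them is a break of $A$, then by~(\ref{c:window}) some edge of
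$\delta(A)$ lies in $G[U_i]$. An edge lies in $G[U_i]$ for at most four values of
$i$. So the number of breaks is at most
$\bigl(12(b-1)^2+4(2b+1)\bigr)|\delta(A)|\le12b^2|\delta(A)|$.
\end{proof}

\section{Track Covers}\label{sec:tracks}
Consider an interval network on a graph $G$. A {\em track cover} of a set
$A\subseteq V(G)$ is a list $\cT$ of non-empty sequences, called {\em tracks},
which together list every vertex of $A$ exactly once. The system $D(\cT)$ has the
variables of the vertices in $A$. It contains all constraints of the network
between these variables. In addition it contains the constraint
\[
r_u-\ell_v\le-1\qquad\text{whenever $v$ immediately follows $u$ on a track.}
\]
We call $\cT$ {\em feasible} if $D(\cT)$ has a solution. For $B\subseteq A$, the
{\em restriction} $\cT[B]$ is the track cover of $B$ formed by the maximal runs
of consecutive elements of a track that lie in $B$.

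A {\em splitting tree} of $A$ is a rooted tree whose nodes are non-empty vertex
sets. Its root is $A$, its leaves are singletons, and every other node is the
disjoint union of its two children. Let $\cF$ be a family of vertex sets. We say
that $\cT$ is {\em $(\cF,K,H)$-decomposable} if $A$ has a splitting tree of
height at most $H$ such that, for every node $B$, we have $B\in\cF$ and $\cT[B]$
has at most $K$ tracks.

For the rest of this section $G$ is connected, and we fix integers $c\ge2$ and
$w,\lambda\ge1$. We also fix an ordering of $G$ of cutwidth at most $w$ in which
every set $A$ has at most $\lambda|\delta(A)|$ breaks. Put
\[
s=\lceil\sqrt c\,\rceil,\quad m=\lceil n^{1/s}\rceil,\quad
d=s+\lfloor c/s\rfloor,\quad q=40s\lambda w^2,\quad h=\lceil\log(n+1)\rceil+q.
\]
Note that $d\le2\sqrt c+1$.

\smallskip\noindent
{\bf Cells and Grids.}
For $0\le j\le s$, a {\em $j$-cell} is a non-empty set of the form
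$[n]\cap\{im^j+1,\dots,(i+1)m^j\}$ with $i$ an integer. The $0$-cells are the
singletons, and $V(G)$ is the only $s$-cell. For $j\ge1$, the {\em grid} of a
$j$-cell is the set of end gaps of the $(j-1)$-cells inside it. A grid has at
most $m+1$ elements. For $j\ge1$, a {\em $j$-segment} is a segment that is a
union of $(j-1)$-cells and lies in one $j$-cell. A {\em $0$-segment} is a
singleton. Thus every $j$-cell is a $j$-segment.

We say that a set of gaps {\em guards} $A$ if every edge leaving $A$ crosses one
of these gaps. Let $\cF$ be the family of all non-empty vertex sets that are
guarded by at most $6s+4$ gaps from a single grid. Every singleton is in $\cF$.

\begin{lemma}\label{lem:family}
Every $A\in\cF$ has $|\delta(A)|\le10sw$, and $\cF$ can be listed in time
$2^{O(sw)}n^{O(1)}$.
\end{lemma}

\begin{proof}
The first statement holds because $6s+4\le10s$. There are at most $sn$ grids. In
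each, the gaps can be chosen in at most
$(m+2)^{10s}\le(4n^{1/s})^{10s}=4^{10s}n^{10}$ ways. This leaves at most
$2^{10sw}$ possibilities for $\delta(A)$. As $G$ is connected, $\delta(A)$
determines $A$ up to complementation.
\end{proof}

The family $\cF$ does not depend on any solution. The main result of this section
is that it is rich enough for all of them.

\begin{lemma}\label{lem:tracks}
If the network has an integral solution of load at most $c$, then $V(G)$ has a
feasible track cover with at most $c^d$ tracks that is
$(\cF,qc^d,dh)$-decomposable.
\end{lemma}

\begin{proof}
Fix such a solution, with intervals $I_v$. For a vertex set $A$, let $\load(A)$
be the load of the intervals $I_v$ with $v\in A$. Call a track cover
{\em proper} if the intervals of each track are disjoint and are listed from left
to right. Since the solution is integral, every proper track cover is feasible.

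A {\em piece of rank at most $e$} is a component $F$ of $G[X]$, where $X$ is a
$j$-segment and $j+\lfloor\load(F)/s\rfloor\le e$. The set $V(G)$ is a piece of
rank at most $d$. So it suffices to prove the following by induction on $e$:
every piece $F$ of rank at most $e$ has a proper track cover with at most $c^e$
tracks that is $(\cF,qc^e,eh)$-decomposable.

This is clear if $|F|=1$. Otherwise let $X$ and $j$ be as in the definition, so
that $e\ge j\ge1$. Let $\mu=\load(F)$, and let $\Gamma$ be the grid of the
$j$-cell that contains $X$.

\smallskip\noindent
{\bf Groups and Fragments.}
Call a segment $Y\subseteq X$ {\em heavy} if $F\cap Y\ne\emptyset$ and
$\load(F\cap Y)>\mu-s$. We divide $X$ into consecutive segments, called
{\em groups}. Each group is the shortest heavy initial segment of what remains of
$X$ that is a union of $(j-1)$-cells. If there is no such segment, the group is
all that remains. Thus every group is heavy, except possibly the last.

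We divide each group into at most two {\em parts}: its last $(j-1)$-cell, and the
rest if this is non-empty. A part of the second kind is a $j$-segment that is not
heavy. The parts of one group have at most three end gaps in total, and these lie
in $\Gamma$.

A {\em fragment} is a component of $G[F\cap Y]$ for a part $Y$. The fragments
partition $F$. Since $F$ is a component of $G[X]$, a fragment in $Y$ is also a
component of $G[Y]$. Either $Y$ is a $(j-1)$-segment, or it is a $j$-segment and
the fragment has load at most $\mu-s$. In both cases the fragment is a piece of
rank at most $e-1$.

For a fragment $P$ let $J_P=\bigcup_{v\in P}I_v$. This is a closed interval,
because $P$ is connected and the intervals of adjacent vertices intersect. Let
$\tau(P)$ be its right endpoint. For every heavy group $Y$, choose a point at
which $\load(F\cap Y)$ is attained, and call it the {\em peak} of $Y$.

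\claim{c:peak}{For every peak $t$, the fragments $P$ with $t\in J_P$ lie in at
most $s$ groups.}

Let $t$ be the peak of $Y$. At most $\mu$ vertices $v\in F$ have $t\in I_v$, and
more than $\mu-s$ of them are in $Y$. So at most $s-1$ of them are in other
groups, which proves~(\ref{c:peak}).

Let $t_1<\dots<t_p$ be the distinct peaks, so $p\le n$, and put $t_0=-\infty$ and
$t_{p+1}=\infty$. For $0\le\alpha<\beta\le p+1$, let $S(\alpha,\beta)$ be the
union of the fragments $P$ with $t_\alpha\le\tau(P)<t_\beta$. In particular
$S(0,p+1)=F$.

\claim{c:guard}{Every set $S(\alpha,\beta)$ is guarded by at most $6s+2$ gaps
from $\Gamma$.}

The two end gaps of $X$ take care of the edges that leave $F$. Any other edge
leaving $S(\alpha,\beta)$ joins two fragments $P,P'$ with
$\tau(P)<t\le\tau(P')$, for some $t\in\{t_\alpha,t_\beta\}$. This $t$ is finite,
so it is a peak. The intervals $J_P$ and $J_{P'}$ intersect, and therefore
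$t\in J_{P'}$. By Lemma~\ref{lem:segment} the edge crosses an end gap of the part
containing $P'$. By~(\ref{c:peak}) there are at most $3s$ such gaps for each of
the two values of $t$. This proves~(\ref{c:guard}).

\claim{c:few}{Every set $S=S(\alpha,\alpha+1)$ consists of at most $q$ fragments.}

We count the groups that meet $S$. A group that meets $S$ and is not contained in
$S$ contains a break of $S$. By~(\ref{c:guard}) we have $|\delta(S)|\le8sw$, so
there are at most $8s\lambda w$ such groups.

Now let $Y\subseteq S$ be a heavy group, with peak $t$. Choose a fragment
$P\subseteq Y$ with $t\in J_P$. Then $t\le\tau(P)<t_{\alpha+1}$. As $t$ is a
peak, it follows that $t\le t_\alpha\le\tau(P)$. So $t_\alpha$ is a peak and lies
in $J_P$. By~(\ref{c:peak}) there are at most $s$ such groups $Y$.

At most one group is not heavy. Hence $S$ meets at most
$8s\lambda w+s+1\le10s\lambda w$ groups. By Lemma~\ref{lem:segment} each group
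contains at most $4w$ fragments, which proves~(\ref{c:few}).

\smallskip\noindent
{\bf The Tracks.}
By induction, every fragment $P$ has a proper track cover $\cT_P$ with at most
$c^{e-1}$ tracks that is $(\cF,qc^{e-1},(e-1)h)$-decomposable. No point lies in
more than $c$ of the intervals $J_P$. So we can color the fragments with $c$
colors such that fragments of the same color have disjoint intervals. For each
color and each $i\le c^{e-1}$, we concatenate the $i$-th tracks of the fragments
of that color, where they exist, in increasing order of $\tau$. The non-empty
sequences obtained form a proper track cover $\cT$ of $F$ with at most $c^e$
tracks.

\smallskip\noindent
{\bf The Splitting Tree.}
We split $F$ in three stages, omitting any split that has an empty side.

In the first stage we start from $S(0,p+1)$. As long as $\beta>\alpha+1$, we
split $S(\alpha,\beta)$ into $S(\alpha,\gamma)$ and $S(\gamma,\beta)$, where
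$\gamma=\lfloor(\alpha+\beta)/2\rfloor$. This takes at most
$\lceil\log(n+1)\rceil$ levels, and the nodes are in $\cF$ by~(\ref{c:guard}).
Each $S(\alpha,\beta)$ meets each track of $\cT$ in at most one run. So the
restriction of $\cT$ to it has at most $c^e$ tracks.

In the second stage consider $S=S(\alpha,\alpha+1)$. List its fragments as
$P_1,P_2,\dots$, so that the parts containing them appear in non-decreasing order
along $X$. Put $U_i=P_i\cup P_{i+1}\cup\cdots$, and split $U_i$ into $P_i$ and
$U_{i+1}$. By~(\ref{c:few}) this takes at most $q$ levels, and $\cT[U_i]$ has at
most $qc^{e-1}$ tracks. To see that $U_i\in\cF$, consider an edge that leaves
$U_i$ but not $S$. It joins $P_{i'}$ to $P_{i''}$ for some $i'<i\le i''$. These
fragments are adjacent, so they lie in different parts. Hence the edge crosses an
end gap of the part containing $P_i$. Together with~(\ref{c:guard}), this shows
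that $U_i$ is guarded by at most $6s+4$ gaps from $\Gamma$.

In the third stage we split each fragment $P$ by the splitting tree that comes
with $\cT_P$. The tracks of $\cT_P$ are runs of distinct tracks of $\cT$. So
$\cT[B]=\cT_P[B]$ for all $B\subseteq P$, and the required properties hold by
induction.

The height of the whole tree is at most $h+(e-1)h=eh$, which completes the
induction.
\end{proof}

\section{Searching for a Track Cover}\label{sec:dp}
We now search for a decomposable track cover by dynamic programming. To keep the
tables small we round their entries, and we use the small height of the splitting
tree to control the error. Lampis~\cite{Lampis} used this device for dynamic
programs over tree decompositions. In our case the rounded numbers are distances
in a system of difference constraints, and they may have either sign.

\begin{lemma}\label{lem:dp}
Suppose we are given an interval network on a graph $G$, a family $\cF$ of vertex
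sets, and positive integers $W,z,K,H,N$ and $1/\eps\ge2$. Assume that $|a|\le W$
in all constraints and $|\delta(A)|\le z$ for all $A\in\cF$. In time
\[
(n|\cF|)^{O(1)}\cdot\bigl(2H\log(2nW)/\eps\bigr)^{O((z+K)^2)}
\]
one can either compute an $\eps$-solution of load at most $N$, or determine that
$V(G)$ has no feasible $(\cF,K,H)$-decomposable track cover with at most $N$
tracks.
\end{lemma}

\begin{proof}
Put $L=2nW$ and $\theta=\eps/(2H+2)$. Let $R$ consist of $\pm L$ and all numbers
$i2^j\in[-L,L]$, where $i,j$ are integers with $|i|\le2/\theta$ and $j\ge0$. Then
$|R|=O(\theta^{-1}\log L)$. For an integer $t\ge-L$, let $\rho(t)$ be the least
element of $R$ that is at least $\min(t,L)$. Also let $\rho(\infty)=L$. We have
\[
\min(t,L)\le\rho(t)\le t+\theta|t|.\tag{$*$}
\]
The upper bound is clear if $t\ge L$ or $|t|\le2/\theta$. Otherwise choose $j$
with $2^j\le\theta|t|<2^{j+1}$, and round $t$ up to a multiple of $2^j$ or to
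$L$, whichever comes first.

\smallskip\noindent
{\bf Summaries.}
Let $\cT$ be a track cover of $A$ with $p$ tracks. Its {\em ports} are the
symbols $\ell_v,r_v$ for $v\in\partial A$, and the symbols
$\mathsf{start}_i,\mathsf{end}_i$ for $i\in[p]$. Every port {\em denotes} a
variable of $D(\cT)$. The ports $\ell_v,r_v$ denote themselves. If the $i$-th
track begins with $u$ and ends with $v$, then $\mathsf{start}_i$ denotes $\ell_u$
and $\mathsf{end}_i$ denotes $r_v$. Different ports may denote the same variable.
The set of ports depends only on $A$ and $p$.

A {\em summary} for $A$ is a pair $(p,M)$, where $p\le K$ and $M$ assigns an
element of $R$ to every ordered pair of ports. It does not record which vertices
begin and end the tracks. We call it {\em $\eta$-sound} for a track cover $\cT$
of $A$ if $\cT$ has $p$ tracks and the following hold.
\begin{enumerate}\setlength{\itemsep}{0pt}
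\item[(i)] Every closed walk $Q$ in $D(\cT)$ has $a_\eta(Q)\ge0$.
\item[(ii)] For all ports $\pi,\pi'$, every walk $Q$ in $D(\cT)$ from the
variable denoted by $\pi$ to the variable denoted by $\pi'$ has
$a_\eta(Q)\ge M(\pi,\pi')$.
\end{enumerate}

We produce summaries in two ways. Each first builds a weighted digraph $Z$ in
which the ports of the new summary are identified with vertices.

For a singleton $A$ we take its unique track cover $\cT$, and let $Z=D(\cT)$.

For a disjoint union $A=A_1\cup A_2$ we {\em merge} summaries $(p_1,M_1)$ for
$A_1$ and $(p_2,M_2)$ for $A_2$ according to a {\em pattern}. A pattern is a way
to concatenate the $p_1+p_2$ tracks, identified by their indices, into a list of
$p\le K$ tracks. The vertices of $Z$ are the ports of the two summaries, taken
disjointly. For $i=1,2$ and all ports $\pi,\pi'$ of the $i$-th summary, $Z$ has
an arc from $\pi$ to $\pi'$ of weight $M_i(\pi,\pi')$. It also has two kinds of
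{\em new} arcs. First, every constraint of the network between $A_1$ and $A_2$ is
an arc of $Z$. Its variables belong to adjacent vertices, so they are ports.
Second, whenever the pattern appends one track to another, there is an arc of
weight $-1$ from the start of the later track to the end of the earlier one.
Since $\partial A\subseteq\partial A_1\cup\partial A_2$, every port for $A$ and
$p$ is identified with a vertex of $Z$ in the natural way.

In both cases we produce nothing if $Z$ has a negative closed walk or a distance
below $-L$. Otherwise we produce the summary with
$M(\pi,\pi')=\rho(\dist_Z(\pi,\pi'))$. The outcome of a merge depends only on the
two sets, their summaries and the pattern.

\claim{c:sound}{A summary produced for a singleton is $2\theta$-sound. Suppose
that two summaries are $\eta$-sound for $\cT_1$ and $\cT_2$, where
$0\le\eta\le1$. Then a summary produced by merging them is $(\eta+2\theta)$-sound
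for the cover $\cT$ that the pattern makes from $\cT_1$ and $\cT_2$.}

Consider a merge. The system $D(\cT)$ consists of $D(\cT_1)$, $D(\cT_2)$ and the
constraints represented by the new arcs. Let $Q$ be a walk as in~(ii). Removing
its new arcs leaves walks, possibly without arcs, each of which runs in one
$D(\cT_i)$ between variables denoted by ports. Replace each of them by the
corresponding arc of $Z$, and apply~(ii) to $\cT_1$ and $\cT_2$. This gives
$\dist_Z(\pi,\pi')\le a_\eta(Q)$. The function $t\mapsto t+\theta|t|$ is
increasing, and $|a_\eta(Q)|\le2\|Q\|$. So $(*)$ yields
\[
M(\pi,\pi')\le a_\eta(Q)+\theta|a_\eta(Q)|\le a_{\eta+2\theta}(Q).
\]
Next let $Q$ be a closed walk. If it has no new arc, then $a_\eta(Q)\ge0$
by~(i) for $\cT_1$ or $\cT_2$. Otherwise the same replacement gives a closed walk
in $Z$ of weight at most $a_\eta(Q)$, so again $a_\eta(Q)\ge0$. For a singleton,
(i) and the inequality $\dist_Z(\pi,\pi')\le a_0(Q)$ are immediate, and the
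displayed calculation applies with $\eta=0$. This proves~(\ref{c:sound}).

\smallskip\noindent
{\bf The Algorithm.}
In round $0$ we produce the summaries for the singletons in $\cF$. In each of the
rounds $1,\dots,H$ we consider all disjoint $A_1,A_2\in\cF$ with
$A_1\cup A_2\in\cF$, and merge their summaries from earlier rounds in all
possible ways. When a summary is first produced for a set, we store it together
with one track cover, made by the pattern from the two covers stored before.
By~(\ref{c:sound}), a summary from round $i$ is $2\theta(i+1)$-sound for its
cover. In particular all stored summaries are $\eps$-sound.

Each set in $\cF$ has at most $K|R|^{(2z+2K)^2}$ summaries, and each merge has
$(2K)^{O(K)}$ patterns. This gives the claimed running time.

Suppose that a summary with $p\le N$ is produced for $V(G)$, and let $\cT$ be its
cover. By~(i) and Lemma~\ref{lem:bf}, we can solve the system obtained from
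$D(\cT)$ by replacing each weight $a$ with $a+\eps|a|$. We output the result,
which is an $\eps$-solution of the network. If $v$ immediately follows $u$ on a
track, then $r_u-\ell_v\le-1+\eps<0$. So the intervals of each track are
disjoint, and the load is at most $N$.

It remains to show that such a summary is produced whenever $V(G)$ has a feasible
$(\cF,K,H)$-decomposable track cover $\cT^*$ with at most $N$ tracks. By
Lemma~\ref{lem:bf}, the system $D(\cT^*)$ has a solution $\varphi$ with values in
$[-L,0]$. For each node $A$ of the splitting tree, fix a numbering of the tracks
of $\cT^*[A]$. For a port $\pi$ of this cover, write $\varphi(\pi)$ for the value
of the variable that it denotes.

\claim{c:complete}{If $A$ is a node of height $i$, then by round $i$ the
algorithm produces a summary $(p,M)$ for $A$ such that $\cT^*[A]$ has $p$ tracks
and $M(\pi,\pi')\ge\varphi(\pi')-\varphi(\pi)$ for all ports $\pi,\pi'$.}

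We use induction on $i$. For a leaf, take the digraph $Z$ of the singleton. If
$A$ has children $A_1$ and $A_2$, then $\cT^*[A]$ arises from $\cT^*[A_1]$ and
$\cT^*[A_2]$ by some pattern. Take the digraph $Z$ for this pattern and the two
summaries given by induction. In either case the weight of each arc of $Z$ is at
least the value of $\varphi$ at its head minus the value at its tail. Hence $Z$
has no negative closed walk, and
$\dist_Z(\pi,\pi')\ge\varphi(\pi')-\varphi(\pi)\ge-L$ for all its vertices
$\pi,\pi'$. So a summary is produced. Since $\varphi(\pi')-\varphi(\pi)\le L$,
the lower bound in $(*)$ proves~(\ref{c:complete}).

Applying~(\ref{c:complete}) to the root completes the proof.
\end{proof}

\section{Proofs of the Main Results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
No constraint involves two components of $G$, and $\eps$-solutions for the
components can be translated apart. So we may assume that $G$ is connected.

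Suppose that there is a solution of load at most $c$, and order the vertices by
their left endpoints. If an edge crosses the gap just before a vertex $v$, then
the interval of its earlier end contains $\ell_v$. So this ordering has cutwidth
at most $b=c\Delta$. We therefore apply Theorem~\ref{thm:cutwidth} with this $b$,
and reject if it finds no ordering.

Otherwise Lemma~\ref{lem:order} gives an ordering as in Section~\ref{sec:tracks},
with $w=2b^2$ and $\lambda=12b^2$. We list $\cF$ by Lemma~\ref{lem:family}. We
then apply Lemma~\ref{lem:dp} with $z=10sw$, $K=qc^d$ and $H=dh$, allowing $c^d$
tracks. If it returns an $\eps$-solution, the load is at most $c^d\le N$. If not,
then by Lemma~\ref{lem:tracks} there is no integral solution of load at most $c$.

For the running time, note that $z+K\le(\Delta N)^{O(1)}$ and
$H\le(\Delta N)^{O(1)}\log 2n$. For all $x,E\ge1$ we have $\ln x\le Ex^{1/E}$,
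and hence $(\log x)^E\le(2E)^Ex$. Taking $x=2nW$ bounds the total time by
$(2/\eps)^{(\Delta N)^{O(1)}}(nW)^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If some vertex has degree more than $2k$, then $\bw(G)>k$. Otherwise form an
interval network on the underlying graph. Besides the mandatory constraints, it
has $r_v-\ell_v\le k$ and $\ell_v-r_v\le-k$ for every vertex $v$, and
$\ell_u-\ell_v\le-1$ for every arc $(u,v)$. A layout $f$ of bandwidth at most $k$
gives the integral solution $I_v=[f(v),f(v)+k]$, of load at most $k+1$. We apply
Theorem~\ref{thm:network} with $c=k+1$, $\Delta=2k$, $W=k$ and $\eps=1/3$. If it
rejects, then $\bw(G)>k$.

Otherwise we obtain intervals of load at most $N=(k+1)^{2\sqrt{k+1}+1}$. Their
lengths lie between $2k/3$ and $4k/3$, and $\ell_u<\ell_v$ for every arc $(u,v)$.
Sort the vertices by their left endpoints, breaking ties arbitrarily. The result
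is a layout of $G$.

Let $uv$ be an edge with $u$ before $v$. Every vertex $x$ from $u$ to $v$ in the
layout satisfies $\ell_u\le\ell_x\le\ell_v\le r_u\le\ell_u+4k/3$. Thus $I_x$
contains $\ell_u+2k/3$ or $\ell_u+4k/3$, and there are at most $2N$ such
vertices. So the bandwidth is less than $2N\le(k+1)^{2\sqrt{k+1}+2}$.
\end{proof}

For Theorem~\ref{thm:poly} we use an observation from~\cite{CLN}. If $n$ is large
in terms of $k$, a parameterized algorithm already runs in polynomial time. If
$n$ is small, a loss that is polylogarithmic in $n$ is acceptable. For the second
case we need to make an undirected layout respect the arcs. The counting of
subsets in the next proof follows Feige~\cite{Feige}.

\begin{lemma}\label{lem:orient}
There is a randomized polynomial time algorithm that, given a mixed graph $G$
with $1\le\bw(G)=k<\infty$ and a layout of its underlying undirected graph of
bandwidth $b$, outputs a layout of $G$. With probability at least $3/4$ this
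layout has bandwidth $O(kb\log^3n)$.
\end{lemma}

\begin{proof}
Consider functions $g$ on $V(G)$ with $g(v)-g(u)\ge1$ for all arcs $(u,v)$ and
$|g(u)-g(v)|\le k'$ for all edges $uv$. By Lemma~\ref{lem:bf} we can find one for
the least possible integer $k'$. Clearly $k'\le k$.

Identify $V(G)$ with $[n]$ by the given layout. Call a segment of $[n]$
{\em dyadic} if it has the form $\{i2^j+1,\dots,(i+1)2^j\}$. Every vertex lies in
at most $\Lambda=\lfloor\log n\rfloor+1$ dyadic segments. For each dyadic segment
$J$ choose $\xi_J\in\{0,1/n,\dots,(n-1)/n\}$ uniformly and independently, and put
\[
x(v)=2b\Lambda\,g(v)+\sum_J\xi_J\,|J\cap[v]|.
\]
The sum changes by at most $b\Lambda$ along an edge. Hence $x(u)<x(v)$ for every
arc $(u,v)$, and $|x(u)-x(v)|\le3kb\Lambda$ for every edge $uv$. We output the
vertices sorted by $x$. It suffices to show that, with probability at least
$3/4$, every closed interval of length $1$ contains $x(v)$ for only
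$O(\Lambda^2)$ vertices $v$.

Let $t=\Lambda+2$. Call a set of vertices $v_1<\dots<v_t$ {\em tight} if its
$x$-values lie in such an interval. Put $y_i=v_{i+1}-v_i$. The segment
$\{v_i+1,\dots,v_{i+1}\}$ contains a dyadic segment $J_i$ with $|J_i|\ge y_i/4$.
The variable $\xi_{J_i}$ has coefficient $|J_i|$ in $x(v_{i+1})-x(v_i)$, and
coefficient $0$ in the other consecutive differences. Fix all variables except
$\xi_{J_1},\dots,\xi_{J_{t-1}}$. The events $|x(v_{i+1})-x(v_i)|\le1$ are then
independent, and the $i$-th has probability at most $2/|J_i|+1/n\le12/y_i$.

We sum over $v_1,y_1,\dots,y_{t-1}$ and use $\sum_{y\le n}1/y\le\Lambda$. This
shows that the expected number of tight sets is at most $n(12\Lambda)^t$. Since
$4n\le2^t$, Markov's inequality shows that with probability at least $3/4$ there
are at most $(24\Lambda)^t$ tight sets. An interval of length $1$ that holds
$z\ge t$ vertices gives $\binom zt\ge(z/t)^t$ tight sets. So
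$z\le24\Lambda t$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
We may assume that $G$ has an edge. Choose an integer $C$ such that the algorithm
of Theorem~\ref{thm:main}, with parameter $j$, runs in time $2^{T(j)}n^{O(1)}$,
where $T(j)=(j+1)^{C\lceil\sqrt j\,\rceil}$. Run it for every $j$ with
$T(j)\le\log n$. Also apply Theorem~\ref{thm:feige} to the underlying graph,
followed by Lemma~\ref{lem:orient}. Output the best layout found. All of this
takes polynomial time.

If $T(k)\le\log n$, the run with $j=k$ gives the required layout. Otherwise
$\log n<T(k)$. Then, with probability at least $1/2$, the layout from
Lemma~\ref{lem:orient} has bandwidth $k^2(\log 2n)^{O(1)}=(k+1)^{O(\sqrt k)}$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
We have shown that a directed acyclic graph of directed bandwidth $k$ can be
given a topological ordering of bandwidth $2^{O(\sqrt k\log k)}$, in
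deterministic FPT time or in randomized polynomial time. These are upper bounds
only, and we make no claim that the function is optimal. We have also not tried
to optimize the exponent of $n$, which comes from the size of $\cF$.

Theorem~\ref{thm:network} has two restrictions that do no harm for bandwidth: the
maximum degree is a parameter, and the running time is polynomial in $W$ rather
than $\log W$. It would be useful for scheduling applications to remove either.

Finally, our proof gives no description of the reasons for large directed
bandwidth. In the undirected case these are trees of three
kinds~\cite{DL,CLN}. The example in the introduction shows that trees do not
suffice in the presence of arcs. Which subgraphs are unavoidable in a directed
acyclic graph of large directed bandwidth?

\end{document}
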